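# The lacunary powers of the Dedekind eta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1985 Serre determined the lacunary even powers of the Dedekind eta function and left the odd powers open. We prove that $\eta^r$ is not lacunary for any odd $r\ge5$, which completes the classification. The main step is a nonvanishing theorem for quadratic twists of newforms of arbitrary even weight.

## 1. Results

Write
$$\prod_{j\ge1}(1-x^j)^r=\sum_{n\ge0}a_r(n)x^n .$$
Macdonald's identities, and the hook length formulas of Nekrasov–Okounkov, Han [Han] and Pétréolle [P], express $a_r(n)$ as a signed sum. The arithmetic question behind these formulas is when the sum vanishes. One calls $\eta^r$ *lacunary* if $a_r(n)=0$ outside a set of density zero.

**Previous results.** By Euler and Jacobi, $\eta$ and $\eta^3$ are lacunary. Serre [Se] proved that for even $r>0$ the lacunary cases are $r=2,4,6,8,10,14,26$. For odd $r\ge5$ the question has remained open; see [HNW] for numerical data. To my knowledge, the best general lower bound for the number of nonzero coefficients up to $X$ was $\gg X/\log X$ (Ono [O], Ono–Skinner [OS]).

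By Waldspurger's theorem, the odd case concerns central $L$-values of quadratic twists of forms of weight $r-1$. A positive proportion of nonvanishing twists was known for special forms with suitable congruences modulo 3 [Ko, V]. For elliptic curves, Goldfeld's conjecture has recently been settled by combining Smith's work [Sm1, Sm2] with a 2-converse theorem (OpenAI [OA]; Burungale–Tian [BT] in rank zero). These results do not cover general weights and coefficient fields.

**Theorem 1.** *For every odd $r\ge5$ and all large $X$,*
$$\sum_{1\le n\le X,\ a_r(n)\ne0}\frac1n\gg_r\log X .$$
*Hence, for integers $r\ge1$, $\eta^r$ is lacunary if and only if $r\in\{1,2,3,4,6,8,10,14,26\}$.*

In particular, Macdonald's series $\eta^{\dim\mathfrak g}$ for a simple Lie algebra $\mathfrak g$ is lacunary exactly when $\mathfrak g$ has rank at most 2. For an integer $t\ge1$, Pétréolle's hook sum $a_{2t^2+t}(n)$ vanishes for almost all $n$ exactly when $t\le2$.

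Let $S\ni2,\infty$ be a finite set of places. Let $\mathcal D_S$ be the set of squarefree $d>0$ that are prime to $S$ and are squares in $\mathbb Q_v$ for all $v\in S$. Let $\chi_d$ be the character of $\mathbb Q(\sqrt d)$. A subscript $d$ on a Galois module denotes the twist by $\chi_d$.

**Theorem 2.** *Let $f$ be a non-CM newform of weight $2k$, level $N$ and trivial character, with $L(f,k)\ne0$. Suppose that some prime $\lambda\mid2$ of its coefficient field divides $a_p(f)$ for all $p\nmid2N$. Then, for every $S$ containing the primes dividing $N$, the set of $d\in\mathcal D_S$ with $L(f\otimes\chi_d,k)\neq0$ has positive lower logarithmic density.*

The hypothesis at $\lambda$ holds in every weight at levels $2^a$ and $3\cdot2^a$ [OT], and it is preserved by quadratic twisting. After one twist making the central value nonzero [FH], Theorem 2 therefore applies to every eigenform of level one.

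**Theorem 3.** *Let $(\rho,V)$ be an irreducible two-dimensional representation of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ over a finite extension $E/\mathbb Q_2$. Suppose it is unramified outside $S$, has cyclotomic determinant, and has pro-2 image. Then*
$$\mathrm{Sha}^1(V_d):=\ker\Big(H^1(\mathbb Z[1/Sd],V_d)\to\bigoplus_{v\in S}H^1(\mathbb Q_v,V_d)\Big)$$
*vanishes for all but $o(X)$ of the $d\le X$ in $\mathcal D_S$.*

We do not prove that the sets in Theorems 1 and 2 have a natural density. Their upper natural density is positive, which is what Serre's question requires.

**Sources of the method.** Sections 2–5 rework Smith's idea of summing higher Cassels–Tate pairings over cubes of twists [Sm1]. Lemma 4.2 is also related to the variation formula in [M]. We use approximate cocycles on a free group and a lattice adapted to each cohomology class. This removes the need for Smith's genericity hypotheses and for the distribution of 2-Selmer groups. Section 6 uses the deformation of Kato's elements over quadratic twists from [OA, BT]. There a functional equation replaces the parity theorem, and a counting argument replaces their construction of special families.

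## 2. Preliminaries for Theorem 3

### Lattices

Complex conjugation $c$ has eigenvalues $\pm1$, so $V$ is absolutely irreducible. The $\mathbb Q_2$-algebra spanned by the image of $\rho$ contains $\operatorname{tr}\rho(g)=\rho(g)+\det\rho(g)\,\rho(g)^{-1}$. It is thus a quaternion algebra over the trace field, and it is split because it contains $(1+\rho(c))/2$. We may therefore assume that $E$ is the trace field and that this algebra is $\operatorname{End}_EV$. Let $\mathcal O,\pi,\mathbf k$ be the integers, a uniformizer and the residue field of $E$.

A *lattice* is a nonzero compact Galois-stable $\mathbb Z_2$-submodule of $V$. It need not be an $\mathcal O$-module. The image of $\rho$ spans an order of $\operatorname{End}_EV$, so there are finitely many lattices up to scaling by $E^\times$. Fix representatives $T$. Our list of modules consists of these, the $\mathcal OT$, and the duals $T^*=\operatorname{Hom}(T,\mathbb Z_2(1))$.

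### Presentations

For finite $\Sigma\supseteq S$, let $G_\Sigma$ be the Galois group of the maximal 2-extension of $\mathbb Q$ unramified outside $\Sigma$. Let $G_v$ be the maximal pro-2 quotient of the absolute Galois group of $\mathbb Q_v$. All our 1-cocycles factor through these groups. A choice of place above $v$ gives a map $G_v\to G_\Sigma$. We fix these choices for $v\in S$ once and for all. By class field theory,
$$H^2(G_\Sigma,\mathbb F_2)\hookrightarrow\bigoplus_{v\in\Sigma\setminus\{2\}}H^2(G_v,\mathbb F_2).\tag{2.1}$$

For odd $p$, the group $G_p$ has an inertia generator $\tau_p$, a Frobenius generator $\sigma_p$, and the single relation $\sigma_p\tau_p\sigma_p^{-1}=\tau_p^p$. Let $\gamma$ be an inertia element at 2 acting on $\mu_{2^\infty}$ by 5. Then $c$, $\gamma$ and the $\tau_p$ for odd $p\in\Sigma$ minimally generate $G_\Sigma$. Let $F_\Sigma$ be the free pro-2 group on them.

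Write $\chi_d=(-1)^{\alpha_d}$. For a prime $q\notin S$, the character $\alpha_q$ is 1 on $\tau_q$ and 0 on the other generators.

Fix a large $X$, and let $F$ be the free group for $\Sigma=S\cup\{p\le X\}$. The smaller $F_\Sigma$ are quotients of $F$, obtained by killing generators. For each $v$, choose a free pro-2 group $F_v$ of finite rank mapping onto $G_v$, and a lift $F_v\to F$. For odd $p$, take $F_p$ free on $\tau_p,\sigma_p$, with $\tau_p$ mapping to the generator $\tau_p$. By (2.1), the local relations at $v\in\Sigma\setminus\{2\}$ normally generate $\ker(F_\Sigma\to G_\Sigma)$; see [Koch, Chapters 6 and 11].

Fix an open normal subgroup $\mathcal N$ of $F_S$, contained in the Frattini subgroup, with the following property. For every $T$ in our list, $\mathcal N$ acts trivially on $T/4T$, and every cocycle $F_S\to T/4T$ vanishes on $\mathcal N$. Let $K$ be the fixed field of the image of $\mathcal N$ in $G_S$. If $p\notin S$ splits completely in $K$, we choose the lift of $\sigma_p$ so that its image in $F_S$ lies in $\mathcal N$.

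### Two analytic lemmas

Put $\omega=\log\log X$ and $\delta=1/(2[K:\mathbb Q])$. Fix $\varepsilon>0$ small in terms of $\delta$ and $\mathbf k$. Define $Y_1,Y_2,Y_3$ by
$$\log Y_1=(\log X)^{\varepsilon},\qquad \log Y_2=(\log X)^{1-\varepsilon},\qquad \log Y_3=(\log X)^{1-\varepsilon/3}.$$
A quantity is *negligible* if it is $O(X\exp(-(\log X)^a))$ for some $a>0$. A sum of $\exp(O(\omega^2))$ uniformly negligible terms is negligible.

For $d\le X$ in $\mathcal D_S$, write $d=p_1\cdots p_\nu$ in increasing order, and put $J=\{i:Y_1\le p_i\le Y_2\}$. We often identify a position $i$ with the prime $p_i$. Call $d$ *regular* if:

- $\nu\le2\omega$, $\ \nu-|J|\le3\varepsilon\omega$, $\ |J|\ge\omega/2$ and $p_\nu\ge Y_3$;
- every conjugacy class of $\mathrm{Gal}(K/\mathbb Q)$ is the Frobenius class of at least $\delta\omega$ primes in $J$.

All but $o(X)$ of the $d$ are regular, by the Turán–Kubilius inequality. Call $J'\subseteq J$ *large* if $|J\setminus J'|\le8$. For regular $d$ and large $J'$, the $\sigma_p$ with $p\in J'$ generate $F_S$.

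For a function $\psi$ from the primes dividing $d$ to an $\mathbb F_2$-vector space, put
$$(R\psi)_p=\sum_{q\mid d}\alpha_q(\sigma_p)(\psi_q+\psi_p).$$
The operator $R$ depends only on the Legendre symbols $(q/p)$.

**Lemma 2.1.** *Each of the following holds for all but $o(X)$ regular $d$.*

*(a) If $\psi$ is supported on at most $4\varepsilon\omega$ primes, and $(R\psi)_p=0$ for all $p\mid d$ that split in $K$, then $\psi=0$.*

*(b) Suppose that each prime $p$ is assigned a set $A_p\subset\mathbf k^2$ that is empty, a point or an affine line, and is not a line when $\mathrm{Frob}_p$ is conjugate to $c$ in $\mathrm{Gal}(K/\mathbb Q)$. Then every $\psi$ with $(\psi_p,(R\psi)_p)\in A_p$ for all $p\mid d$ is constant on $J$. The bound $o(X)$ is uniform in the assignment.*

*Proof.* We use the bilinear estimate [HB, Lemma 4]
$$\sum_{a\sim A,\ b\sim B}u_av_b\Big(\frac ab\Big)\ll AB\min(A,B)^{-1/32},$$
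valid for bounded coefficients supported on odd squarefree integers. Inequalities linking the variables are removed by Perron's formula, at the cost of a power of $\log X$. We count among all squarefree $d\le X$ prime to $S$.

(a) A nonzero $\psi$, composed with a linear form, gives a divisor $e>1$ of $d$ with at most $4\varepsilon\omega$ prime factors, such that $(e/p)=1$ for all split $p\mid d/e$. Fix $\nu$, $J$, the split positions and the positions of $e$. There are $(\log X)^{O(1)}$ choices. At least $\delta\omega/2$ split positions $i\in J$ lie outside $e$.

We claim that the signs $(e/p_i)$ at these positions are jointly equidistributed, with error $O_B(X(\log X)^{-B})$ for every $B$. Given a nonempty product of them, pick one $p_i$ that occurs, and fix all primes except $p_i$ and those of $e$. If $e$ is below a large power of $\log X$, sum over $p_i$ using the Siegel–Walfisz theorem over $K$ [G]. Otherwise apply the bilinear estimate in $e$ and $p_i$. This proves the claim. The number of exceptions is therefore
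$$\ll X2^{-\delta\omega/2}\sum_{j\le4\varepsilon\omega}\binom{\lfloor2\omega\rfloor}{j}+o(X)=o(X).$$

(b) Fix $\nu$, $J$, the sets $A_{p_i}$, the classes $p_i\bmod4$, and the symbols involving a position outside $J$. The symbols $(p_i/p_j)$ with $i<j$ in $J$ are then jointly equidistributed with negligible error. This follows by applying the bilinear estimate to one pair in each nonempty product of symbols. We may thus treat these symbols as independent random signs.

Let $\psi$ be nonconstant on $J$, and let $U\neq0$ be the $\mathbb F_2$-span of its differences on $J$. Choose a bounded set $A\subset J$ on which the differences already span $U$. Condition on all symbols except those joining $A$ to $J\setminus A$. The $(R\psi)_p$ with $p\in J\setminus A$ are then independent, and each is uniform on a coset of $U$. So $\psi$ is a solution with probability at most $\prod_{p\in J\setminus A}m_p(\psi_p)$, where
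$$m_p(a)=\min\big(1,\ \#\{b:(a,b)\in A_p\}/|U|\big).$$
The sum of $m_p$ over a coset of $U$ is at most 1, and at most $1/2$ if $A_p$ is not a line. Summing over $\psi$ bounds the probability of an exception by $\omega^{O(1)}|\mathbf k|^{3\varepsilon\omega}2^{-\delta\omega}=o(1)$. ∎

Call $d$ *typical* if it is regular, satisfies (a), and satisfies (b) for the boundedly many assignments that arise in Proposition 3.3.

**Lemma 2.2.** *Fix $n_0$. The places above the primes $q\in(Y_2,X]$ can be chosen so that the following holds. Let $L/\mathbb Q$ be a Galois 2-extension of degree at most $n_0$, ramified at no more than $n_0$ primes, all at most $Y_2$. Let $\Psi:\mathrm{Gal}(L/\mathbb Q)\to\{\pm1\}$ satisfy $\Psi(\sigma\kappa)=-\Psi(\sigma)$ for all $\sigma$ and some $\kappa$ in the commutator subgroup. Then*
$$\sum_{Y_2<q\le x}\Psi(\sigma_q)\ll x\exp(-(\log X)^{\varepsilon/2})\qquad(Y_3/2\le x\le X).$$

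*Proof.* Choose the places independently at random. The expectation of $\Psi(\sigma_q)$ is a class function of $\mathrm{Frob}_q$ orthogonal to all characters of degree one. If $\varrho$ is irreducible of degree at least 2, then $L(s,\varrho)$ is an entire Hecke $L$-function occurring at least twice in $\zeta_L(s)$. An exceptional zero of $\zeta_L$ is simple, so $L(s,\varrho)$ has none. Since $\log|\operatorname{disc}L|\ll\log Y_2$, the prime number theorem [IK, Theorem 5.13] gives the stated bound for the expected sum.

There are $X^{O(1)}$ triples $(L,\Psi,x)$ with $x$ an integer. By Hoeffding's inequality, each sum differs from its expectation by more than $x^{2/3}$ with probability at most $2\exp(-x^{1/3}/2)$. Hence some choice works for all triples. ∎

## 3. Approximate cocycles

Let $T$ be in our list. Put $W=T/2T$ and $\Sigma=S\cup\{p\mid d\}$. A *vector* $x$ for $T$ consists of:

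- an element $x(g)\in T$ for each generator $g$ of $F_S$;
- an element $x_p\in T$ for each of the $\nu$ positions;
- a cocycle $\xi_v\in Z^1(G_v,T)$ for each $v\in S$.

The module of vectors depends on $d$ only through $\nu$. Given $d$, a vector defines a cocycle $x:F_\Sigma\to T_d$ by setting $x(\tau_p)=2x_p$. It has *level $m$* if
$$x(\sigma_p)\equiv(1-\sigma_p)x_p\pmod{2^m}\quad(p\mid d),\qquad x|_{F_v}\equiv\xi_v\pmod{2^{m+1}}\quad(v\in S).\tag{3.1}$$
Let $\mathcal A_m(T,d)$ be the module of these vectors.

The value of $x$ on the relation at $p\mid d$ is $2\big(x(\sigma_p)-(1-\sigma_p)x_p\big)$. So a vector of level $m$ descends modulo $2^{m+1}$ to a cocycle on $G_\Sigma$. On $G_p$ it is congruent to $g\mapsto(1-g)x_p$ modulo $2^m$.

A vector is *exact* if it has every level. The exact vectors are the cocycles $G_\Sigma\to T_d$ with $x(\tau_p)\in2T$ for all $p\mid d$. They include the coboundaries, for which $x_p$ is independent of $p$. A vector is *strict* if every $\xi_v$ has torsion cohomology class.

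The *pattern* $\bar x$ consists of the cocycle $z_x=x\bmod2$ on $F_S$ and the elements $\bar x_p\in W$. At any positive level, $z_x=\partial\bar x_p$ on $G_p$.

Suppose $x$ has level 2. Let $x^0:F_S\to T$ be the untwisted cocycle with the same values on the generators. Then $x\equiv x^0+2w\pmod4$, where $w:F_\Sigma\to W$ vanishes on the generators of $F_S$ and
$$w(\tau_p)=\bar x_p,\qquad w(gh)=w(g)+gw(h)+\alpha_d(g)\,gz_x(h).$$
Put $w_p=w(\sigma_p)+\alpha_d(\sigma_p)\sigma_p\bar x_p$. Then (3.1) gives
$$(1-\rho(\sigma_p))x_p-2w_p\equiv x^0(\sigma_p)\pmod4.\tag{3.2}$$

**Lemma 3.1.** *Let $d$ be regular and let $x$ have level 2. In a quotient module of $W$, let $W'$ be a submodule containing all $\bar x_p$ and all values of $z_x$. Let $\lambda$ be an equivariant map from $W'$ to a trivial module, and put $\psi_p=\lambda(\bar x_p)$. Then $\lambda z_x=0$ and $\lambda(w_p)=(R\psi)_p$. Moreover $(R\psi)_p=0$ if $p$ splits in $K$.*

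*Proof.* The homomorphism $\lambda z_x$ kills each $\sigma_p$, so it is zero. Hence $\lambda w$ is the homomorphism $\sum_{q\mid d}\psi_q\alpha_q$, which gives the second assertion. For split $p$, (3.2) says $w_p=0$. ∎

Lemma 2.1(a) now has two consequences for typical $d$ and large $J'$.

**(S1)** If such a $\psi$ is constant on $J'$, it is constant.

**(S2)** If $z_x$ and the $\bar x_p$ with $p\in J'$ vanish in a quotient of $W$, then all $\bar x_p$ vanish there.

To deduce (S2), apply (S1) to the module generated by the $\bar x_p$. A nonzero $\mathbb F_2$-module for a 2-group has a nonzero invariant linear form.

A pattern $\bar y$ for $T$ is *spread* if the differences $\bar y_i+\bar y_j$, for $i,j\in J$, generate $W$ as a Galois module. Patterns $\bar y$ for $T$ and $\bar x$ for $T^*$ are *symmetric* if
$$\langle g(\bar y_{i_1}+\bar y_{i_2}),\ \bar x_{i_3}+\bar x_{i_4}\rangle=\langle \bar y_{i_3}+\bar y_{i_4},\ g(\bar x_{i_1}+\bar x_{i_2})\rangle\tag{3.3}$$
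for all $g\in F_S$ and all distinct $i_1,\dots,i_4\in J$.

**Lemma 3.2.** *Let $d$ be typical. The following bounds depend only on $V$ and $S$.*

*(a) If $\bar y$ is spread, only $O(1)$ patterns of level 2 are symmetric with it.*

*(b) The numbers of patterns of level 4 for $T$ and for $T^*$ have bounded ratio.*

*Proof.* (a) These patterns form a group. Choose a bounded set $A\subset J$ on which the differences of $\bar y$ generate $W$. On a subgroup of bounded index, $z_x=0$ and $\bar x$ vanishes on $A$ and at one further position of $J$. By (3.3), $\bar x$ then vanishes on $J$. By (S2) it is zero.

(b) For $j\le3$, let $Z_j$ be the group of cocycles $G_\Sigma\to T_d/2^j$ that vanish on $G_v$ for $v\in S$ and lift to $Z^1(G_p,T_d)$ for $p\mid d$. Consider the vectors of level 4 whose data at $S$ are divisible by $2^5$. They have bounded index in $\mathcal A_4$, and $x\mapsto x/2\bmod8$ maps them to $Z_3$.

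The image has bounded index. Indeed, an element of $Z_3$ lifts to a vector satisfying the level 4 conditions at $p\mid d$, and the conditions at $S$ modulo $2^4$. Only boundedly many binary conditions remain. The patterns correspond to reductions modulo 2. The modules of local cocycles are saturated, so the kernel of $Z_3\to Z_1$ is isomorphic to $Z_2$. The number of patterns is therefore $\asymp|Z_3|/|Z_2|$.

Finally, $|Z_j|$ is comparable to the order of the Selmer group of $T_d/2^j$ whose local condition at $p\mid d$ is the image of $H^1(\mathbb Q_p,T_d)$. Since $V_d$ has no local cohomology at $p$, these conditions for $T$ and $T^*$ are exact annihilators, and the first has order $|H^0(\mathbb Q_p,T_d/2^j)|$. The Greenberg–Wiles formula [NSW, §8.7] gives $|Z_j(T)|\asymp|Z_j(T^*)|$. ∎

**Proposition 3.3.** *Let $d$ be typical with $\mathrm{Sha}^1(V_d)\ne0$. For one of the representatives $T$, there are exact vectors $y$ for $T$ and $x$ for $T^*$ such that $y$ is strict, $\bar y$ is spread, and $\bar y,\bar x$ are not symmetric.*

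*Proof.* **Choice of $y$.** Represent a nonzero class of $\mathrm{Sha}^1(V_d)$ by a cocycle $y$ with $y(\tau_{p_1})=0$. Let $T$ be the lattice generated by the values of $y$ and the elements $y_p=y(\tau_p)/2$. After scaling, $T$ is one of our representatives. The vector $y$ is exact and strict.

The differences of $\bar y$ on any large $J'$ generate $W$. Otherwise a nonzero invariant linear form $\lambda$ kills them. By (S1), $\lambda(\bar y_p)=\lambda(\bar y_{p_1})=0$ for all $p$. Also $\lambda z_y=0$. This contradicts the definition of $T$.

**Choice of $x$.** Put $T'=\mathcal OT$ and $W'=T'/\pi T'$, and fix a perfect alternating pairing $T'\times T'\to\mathcal O(1)$. Poitou–Tate duality gives $H^2(\mathbb Z[1/Sd],V_d)\ne0$. The Euler characteristic formula then gives $\dim H^1\ge2$. So there is an exact vector $x$ for $T'$ that is primitive modulo the saturated $\mathcal O$-span of $y$ and the coboundaries. For the rest of this proof, bars denote reduction modulo $\pi$.

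Suppose (3.3) fails in $\mathbf k$. Choose a $\mathbb Z_2$-linear map $\mathcal O\to\mathbb Z_2$ whose reduction factors through $\mathbf k$ and distinguishes the two sides. It induces a map $T'\to T^*$, and the image of $x$ proves the proposition. It remains to rule out (3.3) in $\mathbf k$.

**The symmetric case.** Choose a basis $e_s=g_s(\bar y_{i_s}+\bar y_{j_s})$, $s=1,2$, of $W'$. Put $e'_s=g_s(\bar x_{i_s}+\bar x_{j_s})$, and define $L\in\operatorname{End}_{\mathbf k}W'$ by $\langle e_s,Lu\rangle=\langle u,e_s'\rangle$. Let $J'$ be $J$ with the $i_s,j_s$ removed. By (3.3),
$$g(\bar x_i+\bar x_j)=Lg(\bar y_i+\bar y_j)\qquad(i,j\in J',\ g\in F_S).$$
Thus $L$ is equivariant. Apply (3.3) again, using two disjoint subsets of $J'$ on each of which the differences of $\bar y$ generate $W'$. This gives $\langle u,Lu'\rangle=\langle u',Lu\rangle$, so $\operatorname{tr}L=0$. In characteristic 2, $L$ is therefore a scalar plus a nilpotent.

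Subtracting from $x$ a multiple of $y$ and a coboundary, we may assume that $L^2=0$ and $\bar x_p=L\bar y_p$ on $J'$. The Galois action on $LW'$ is trivial. Hence $z_x(\sigma_p)=0$ in $W'$ for $p\in J'$, and so $z_x=0$ in $W'$. By (S2), all $\bar x_p$ lie in $LW'$. Lemmas 3.1 and 2.1(a), applied to $\bar x_p-L\bar y_p$, now give $\bar x_p=L\bar y_p$ for every $p\mid d$.

If $L=0$, then $x$ is divisible by $\pi$, contrary to its choice. Otherwise identify $LW'$ with $\mathbf k$, and put $\psi_p=\bar x_p$. Then $\psi$ is nonconstant on $J$, and Lemma 3.1 gives
$$(\psi_p,(R\psi)_p)=(\bar x_p,w^x_p)=L(\bar y_p,w_p^y).$$

Let $\Pi_p\subset W'^2$ be the reduction of $\{(u,w)\in T'^2:(1-\rho(\sigma_p))u=2w\}$. It has dimension 2. By (3.2), the pair $(\bar x_p,w_p^x)$ lies in a coset of $\Pi_p$ determined by $\sigma_p$ and $x^0\bmod4$. The same holds for $y$. So $(\psi_p,(R\psi)_p)$ lies in a set $A_p$ that is empty or a coset of $\Pi_p\cap L\Pi_p$. The assignment $p\mapsto A_p$ depends only on $T'$, $L$ and $x^0,y^0\bmod4$, for which there are boundedly many choices.

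The space $\Pi_p\cap L\Pi_p$ lies in both $L\Pi_p$ and $\Pi_p\cap\ker L$, whose dimensions sum to 2. So it has dimension at most 1.

If $\mathrm{Frob}_p$ is conjugate to $c$ in $\mathrm{Gal}(K/\mathbb Q)$, then $\rho(\sigma_p)$ is congruent modulo 4 to an involution of determinant $-1$, which defines the same $\Pi_p$. In the coordinates $(u-w,w)$, the space $\Pi_p$ is then the product of the reductions of the two eigenlines. A line meets its image under a nilpotent map trivially, so $\Pi_p\cap L\Pi_p=0$. This contradicts Lemma 2.1(b). ∎

## 4. The obstruction and its variation

Let $a$ be a $\mu_n$-valued 3-cocycle on the full Galois group unramified outside $\Sigma$, where $n$ is a power of 2. Suppose we are given local 2-cochains $\beta_v$ with $\partial\beta_v=a$, for $v\in\Sigma$. Then $a=\partial b$, because $H^3$ is detected at the real place [NSW, §8.6]. Put
$$\int(a;\beta)=\sum_{v\in\Sigma}\operatorname{inv}_v(\beta_v-b).$$
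By reciprocity this is independent of $b$.

Let $y\in\mathcal A_m(T,d)$ and $x\in\mathcal A_m(T^*,d)$. Lift the cocycle $x\bmod2^{m+1}$ to a cochain $\tilde x$ modulo $2^{m+2}$ on $G_\Sigma$. With $\xi_v$ the local cocycles of $x$, define cochains valued in $W^*=T^*/2T^*$ by
$$o=\partial\tilde x/2^{m+1},\qquad e_v=(\tilde x-\xi_v)/2^{m+1}\quad(v\in S).$$
Then $\partial e_v=o$. Define
$$\Phi_d(y,x)=\int\big(z_y\cup o;\ \ \bar y_p\cup o\ \ (p\mid d),\ \ z_y\cup e_v\ \ (v\in S)\big)\in\mathbb F_2 .$$

Changing $\tilde x$ changes these data by a coboundary, so $\Phi_d$ is well defined. It is additive in $x$, and depends on $y$ only through its pattern. It is unchanged if we add to $\Sigma$ a prime $p$ equipped with a $\bar y_p$ satisfying $z_y=\partial\bar y_p$ on $G_p$, since the new local term is unramified.

**Lemma 4.1.** *If $\bar y$ is the pattern of a strict vector $y'$ of level $m+2$, then $\Phi_d(y,x)=0$ for all $x\in\mathcal A_m(T^*,d)$.*

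*Proof.* Embed $\mu_2$ in $\mu_{2^{m+2}}$. The global cocycle becomes $y'\cup\partial\tilde x$, so we may take $b=-y'\cup\tilde x$. At $p\mid d$ we have $y'=-\partial y'_p$, and hence $\beta_p-b=-\partial(y_p'\cup\tilde x)$. At $v\in S$ we get $\beta_v-b=\xi_v'\cup\xi_v$. This is the reduction of a torsion class in the torsion-free group $H^2(\mathbb Q_v,\mathbb Z_2(1))$. All local invariants therefore vanish. ∎

We need one local formula. Let $p$ be odd, and let $\phi$ be an $\mathbb F_2$-valued 2-cocycle on $G_p$. Suppose that $\phi(1,h)=0$ and that $\phi(g,h)$ depends on $g$ only modulo inertia. Then
$$\operatorname{inv}_p\phi=\phi(\sigma_p,\tau_p).\tag{4.1}$$
This follows by evaluating the relation $\sigma_p\tau_p=\tau_p^p\sigma_p$ in the associated central extension.

Let $m\ge4$, and choose distinct positions $i_1,\dots,i_m\in J$. Let the primes $\mathbf q=(q_1,\dots,q_m)$ in these positions vary, together with the prime $q$ in position $\nu$. Fix all other primes, and write $d(\mathbf q,q)$ for the product. Two tuples $\mathbf q^0,\mathbf q^1$ with $2m$ distinct entries span a *cube* of $2^m$ tuples.

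**Lemma 4.2.** *Fix a cube and a nonempty set $\mathcal Q$ of last primes. Suppose that the $d(\mathbf q,q)$, for $\mathbf q$ in the cube and $q\in\mathcal Q$, all lie in $\mathcal D_S$ and have the same Legendre symbols between positions. Suppose that $y$ is strict, and that $y$ and $x$ have level $m$ for all these integers. Put $\Sigma'=S\cup\{q_s^0,q_s^1:s\le m\}$.*

*Then there is a function $\Theta:G_{\Sigma'}\to\mathbb F_2$, factoring through a quotient of order $O_m(1)$, such that*
$$\sum_{\mathbf q\in\mathrm{cube}}\Phi_{d(\mathbf q,q)}(y,x)+\Theta(\sigma_q)$$
*is independent of $q\in\mathcal Q$. If (3.3) fails for $g,i_1,\dots,i_4$, then $\Theta(\sigma\kappa)=\Theta(\sigma)+1$ for all $\sigma$, where $\tau_s=\tau_{q_s^1}$ and*
$$\kappa=\Big[\,g[\tau_1,\tau_2]g^{-1},\ [\tau_m,[\dots,[\tau_5,[\tau_3,\tau_4]]\dots]]\,\Big].$$

*Proof.* **Step 1: group rings.** Take distinct $q,q'\in\mathcal Q$, and let $\Sigma$ contain $S$ and all primes involved. (If $|\mathcal Q|=1$, omit $q'$; only the construction of $\Theta$ and Step 5 are then needed.)

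Let $\Delta=(\mathbb Z/2)^m$, with generators $h_s$, and put $\mathbf N=\sum_{h\in\Delta}h$. Map $G_\Sigma$ to $\Delta$ by the characters $\alpha_{q_s^0q_s^1}$. The specializations of $T^*_{d(\mathbf q^0,q)}\otimes\mathbb Z_2[\Delta]$ at the characters of $\Delta$ are the twists at the vertices of the cube. Define a cocycle $\mathbf X_q$ on $F_\Sigma$ with values in this module by
$$\mathbf X_q(g)=x(g)\ \text{ on the generators of }F_S,\qquad \mathbf X_q(\tau_p)=(1-\tau_p)x_p\quad(p\in\Sigma\setminus S).$$
It specializes to the cocycle $x$ at each vertex. Define $\mathbf Y_q$ from $y$ in the same way.

By Fourier inversion,
$$\text{if }u\in\mathbb Z_2[\Delta]\text{ has character values }2^{m+1}u_\chi\text{ with }u_\chi\in\mathbb Z_2,\text{ then }u\equiv2\mathbf N\textstyle\sum_\chi u_\chi\pmod4.\tag{4.2}$$
Hence the reductions $\mathbf X,\mathbf Y$ modulo 2 vanish on the relations. They are independent of $q$ and descend to $G_{\Sigma'}$. Their augmentations are $z_x$ and $z_y$.

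Pair $W[\Delta]$ with $W^*[\Delta]$ by making $\Delta$ orthonormal. Then $\langle u,\mathbf Nu'\rangle=\langle\operatorname{aug}u,u'\rangle$ for $u'\in W^*$. For $p\in\Sigma\setminus S$, the local cocycle $\delta_p=\mathbf Y+\partial\bar y_p$ vanishes on inertia and has augmentation zero.

**Step 2: the cup product vanishes.** At $p\in\Sigma'\setminus S$, both $\mathbf Y$ and $\mathbf X$ are cohomologous to cocycles vanishing on inertia. By (4.1), $\mathbf Y\cup\mathbf X$ is trivial there. At $v\in S$ it is the reduction of $\xi_v^y\cup\xi_v^x$, which is trivial because $y$ is strict. By (2.1) there is a cochain $\zeta$ on $G_{\Sigma'}$ with $\partial\zeta=\mathbf Y\cup\mathbf X$.

**Step 3: comparison of $q$ and $q'$.** Compose all cocycles with one continuous section $G_\Sigma\to F_\Sigma$ sending 1 to 1, and denote the results by tildes. Let $\mathbf o$ and $\mathbf e_v$ be the sums of $o$ and $e_v$ over all $2^{m+1}$ twists. Put
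$$\alpha=\alpha_{qq'},\qquad \mathbf w=\tfrac12(\tilde{\mathbf X}_q-\tilde{\mathbf X}_{q'})+\alpha\mathbf X\pmod 2,$$
where $\alpha\mathbf X$ is the pointwise product. The Galois actions for $q$ and $q'$ differ by $(-1)^\alpha$, and $\partial(\alpha\mathbf X)=\alpha\cup\mathbf X+\mathbf X\cup\alpha$. So (4.2) gives
$$\mathbf N\mathbf o=\partial\mathbf w+\mathbf X\cup\alpha,\qquad \mathbf N\mathbf e_v=\mathbf w|_{G_v}\quad(v\in S).$$
Therefore $z_y\cup\mathbf o=\partial b$ with $b=\mathbf Y\cup\mathbf w+\zeta\cup\alpha$.

**Step 4: local invariants.** The sum of the $2^{m+1}$ values of $\Phi$ is $\sum_v\operatorname{inv}_v(\beta_v-b)$. At $v\in S$ we have $\alpha=0$ and $b=z_y\cup\mathbf e_v$, so the local term is zero. At $p\notin S$, the local cocycle $\bar y_p\cup\mathbf o+b$ differs by $\partial(\bar y_p\cup\mathbf w)$ from
$$\delta_p\cup\mathbf w+(\bar y_p\cup\mathbf X+\zeta)\cup\alpha .$$

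If $p\ne q,q'$, then $\alpha$ vanishes on $G_p$, by the hypothesis on Legendre symbols. Also $\mathbf w(\tau_p)\in\mathbf NW^*$. Indeed, $\mathbf X_q$ and $\mathbf X_{q'}$ agree on the generator $\tau_p$, and by (4.2) their values on relations lie in $2\mathbf NW^*$ modulo 4. Since $\delta_p$ has augmentation zero, the invariant vanishes by (4.1).

If $p\in\{q,q'\}$, the same argument gives $\mathbf w(\tau_p)\in\bar x_\nu+\mathbf NW^*$. Also $\alpha(\tau_p)=1$. By (4.1), the invariant is $\Theta(\sigma_p)$, where
$$\Theta(\sigma)=\langle\mathbf Y(\sigma)+(1+\sigma)\bar y_\nu,\ \sigma\bar x_\nu\rangle+\langle\bar y_\nu,\mathbf X(\sigma)\rangle+\zeta(\sigma).$$
The Galois action together with $\mathbf Y,\mathbf X,\zeta$ defines a homomorphism to a group of order $O_m(1)$, through which $\Theta$ factors. This proves the first assertion.

**Step 5: the commutator.** Write $\kappa=[a,a']$ as displayed, and put $t_s=1+h_s$. Both $a$ and $a'$ act trivially on $W[\Delta]$ and $W^*[\Delta]$. Since $\mathbf X(\tau_s)=t_s\bar x_{i_s}$, we find
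$$\mathbf X(a)=g\,t_1t_2(\bar x_{i_1}+\bar x_{i_2}),\qquad \mathbf X(a')=t_3\cdots t_m(\bar x_{i_3}+\bar x_{i_4}),$$
and likewise for $\mathbf Y$. We have $\mathbf X(\kappa)=\mathbf Y(\kappa)=0$, while
$$\zeta(\kappa)=\langle\mathbf Y(a),\mathbf X(a')\rangle+\langle\mathbf Y(a'),\mathbf X(a)\rangle .$$
Now $\langle ht_1t_2,\,t_3\cdots t_m\rangle=1$ for every $h\in\Delta$. So $\zeta(\kappa)$ is the difference of the two sides of (3.3), which is 1. ∎

## 5. Proof of Theorem 3

Fix an upper bound for the levels $m$ to be used. Choose places by Lemma 2.2, with $n_0$ large in terms of that bound.

Consider the $d\le X$ in $\mathcal D_S$ with $\nu\le2\omega$, $|J|\ge\omega/2$ and $p_\nu\ge Y_3$. Partition them into *$m$-classes* according to $\nu$, $J$, the Legendre symbols between positions, and the modules $\mathcal A_j(T,d)$ and $\mathcal A_j(T^*,d)$ for $j\le m$. There are $\exp(O_m(\omega^2))$ classes.

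**Proposition 5.1.** *Let $\mathcal C$ be an $m$-class, with $m\ge4$. Let $y$ and $x$ have level $m$ on $\mathcal C$, with $y$ strict and $\bar y,\bar x$ not symmetric. Then $\sum_{d\in\mathcal C}(-1)^{\Phi_d(y,x)}$ is negligible, uniformly in $\mathcal C,y,x$.*

*Proof.* Choose $i_1,\dots,i_m\in J$ so that (3.3) fails for the first four. Vary the $m+1$ primes $(\mathbf q,q)$ as in Section 4, and fix the others, with product $d_0$.

**Step 1: the shape of a class.** A *cylinder* is an intersection of sets each of which is independent of at least one of the $m+1$ variables. We claim that, apart from the condition $d\le X$, the class is a disjoint union of $\exp(O_m(\omega^2))$ cylinders.

Take any vector $u$. For a set $I$ of variable positions, let $u^I$ be the cocycle on $F$ obtained by omitting from $d$ the variable primes outside $I$. These cocycles are specializations of one cocycle over $\mathbb Z_2[(\mathbb Z/2)^{m+1}]$, in which the $s$-th variable inertia generator acts by $h_s$ and has value $(1-h_s)u_s$. Expanding in the products of the $1-h_s$ gives
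$$u^I(g)=\sum_{I'\subseteq I}2^{|I'|}b_{I'}(g)$$
with integral $b_{I'}(g)$. By Möbius inversion, $b_I(g)$ depends only on $g$ and on the variable primes in $I$.

The conditions (3.1) at $S$ involve only the $b_I$ with $|I|\le m$. Those at $p\mid d$ involve $p$, individual symbols, and the $b_I(\sigma_p)$ with $|I|\le m-1$. Each of these data omits a variable. Recording them modulo $2^{m+1}$ for a basis of vectors takes $O_m(\omega^2)$ bits. The remaining conditions are determined by data involving at most two variables each. This proves the claim.

**Step 2: Cauchy–Schwarz.** Restrict each variable to a dyadic interval, and let $\mathbb E$ denote the average over the integers in these intervals. Suppose $|b_s|\le1$, that $b_0$ omits $q$, and that $b_s$ omits $q_s$ for $s\ge1$. For real $\phi$, applying Cauchy–Schwarz $m$ times gives
$$\big|\mathbb E\,\phi\, b_0b_1\cdots b_m\big|^{2^m}\le\mathbb E_{\mathbf q^0,\mathbf q^1}\Big|\mathbb E_q\prod_{\mathbf q\in\mathrm{cube}}\phi(\mathbf q,q)\Big|.\tag{5.1}$$
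Tuples with repeated entries contribute $O_m(1/Y_1)$, and we discard them.

Apply (5.1) with $\phi$ equal to $(-1)^{\Phi_d(y,x)}$ times the indicators of one cylinder and of $d\le X$. By Lemma 4.2, the inner product equals $\pm(-1)^{\Theta_{\mathbf q^0,\mathbf q^1}(\sigma_q)}$ on its support, with a sign independent of $q$.

Now fix $\mathbf q^0$. As a function of $(\mathbf q^1,q)$, the indicator of this support is the indicator of $d(\mathbf q^1,q)\le X$ times functions that each omit a variable. Apply (5.1) a second time. Keep in $\phi$ the size condition, the condition that $q\ge Y_3$ is prime, and the condition that $\Theta$ is defined. We are left with sums, over the primes $q$ in an interval, of
$$\Psi(\sigma_q)=\prod_{\mathbf q}(-1)^{\Theta_{\mathbf q^0,\mathbf q}(\sigma_q)},$$
where $\mathbf q$ runs over the cube spanned by two tuples $\mathbf q^1,\mathbf q^2$.

Let $\kappa$ be the commutator attached to $\mathbf q^1$. It reverses the sign of the factor with $\mathbf q=\mathbf q^1$. Every other factor is defined on a group in which some $\tau_{q_s^1}$ is trivial, and there $\kappa=1$. So $\Psi(\sigma\kappa)=-\Psi(\sigma)$, and Lemma 2.2 applies.

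The original average is thus $O(\exp(-4^{-m}(\log X)^{\varepsilon/2}))$. Each relevant box has volume $O_m(X/d_0)$. Summing over boxes, cylinders and $d_0$ proves the proposition. ∎

Fix a representative $T$. Let $n_m(d)$ count the spread patterns $\bar y$ of strict vectors of level $m$ for which some pattern of level $m$ for $T^*$ is not symmetric with $\bar y$. For such $\bar y$, let $s(\bar y)$ be the proportion of the patterns of level $m$ for $T^*$ that are symmetric with it. These form a proper subgroup, so $s(\bar y)\le1/2$. All these data are constant on an $m$-class $\mathcal C$.

A pattern counted by $n_{m+2}(d)$ is also counted by $n_m(d)$. The average of $(-1)^{\Phi_d(y,x)}$ over $x\in\mathcal A_m(T^*,d)/2$ is always 0 or 1. By Lemma 4.1, it is 1 if $\bar y$ is counted by $n_{m+2}(d)$. Proposition 5.1 therefore gives
$$\sum_{d\in\mathcal C}n_{m+2}(d)\le|\mathcal C|\sum_{\bar y}s(\bar y)+\text{negligible},\tag{5.2}$$
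where $\bar y$ runs over the patterns counted by $n_m$.

Let $\Omega$ be the union of the 4-classes that contain a typical integer. On these classes, Lemma 3.2 gives $\sum_{\bar y}s(\bar y)\le C$ for $m=4$, with $C$ depending only on $V$ and $S$. Applying (5.2) first with this bound, and then repeatedly with $s(\bar y)\le1/2$, yields
$$\sum_{d\in\Omega}n_{6+2j}(d)\le2^{-j}CX+o(X)$$
for each fixed $j\ge0$.

By Proposition 3.3, a typical $d$ with $\mathrm{Sha}^1(V_d)\ne0$ has $n_m(d)\ge1$ for all $m$, for one of the finitely many $T$. So the set of $d$ with $\mathrm{Sha}^1(V_d)\ne0$ has upper density $O(2^{-j})$ for every $j$. This proves Theorem 3. ∎

## 6. Proof of Theorem 2

Let $V$ be the self-dual twist of the $\lambda$-adic representation of $f$, over a field $E$. Let $T$ be a stable $\mathcal O$-lattice. The representation is irreducible with cyclotomic determinant. Its traces vanish modulo $\pi$, so its image is pro-2, and Theorem 3 applies.

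By purity (Deligne, Carayol, Saito), $H^0(\mathbb Q_v,V_d)=0$ at all finite places. Hence the local $H^2$ vanish, the local $H^1$ vanish for $v\ne2$, and $H^1(\mathbb Q_2,V)$ has dimension 2.

### Kato's results

Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_2$-extension, and put $\Lambda=\mathcal O[[\Gamma]]=\mathcal O[[t]]$. For $d\in\mathcal D_S$ and $\Sigma\supseteq S\cup\{p\mid d\}$, consider the Iwasawa cohomology
$$\mathbf H^i_{d,\Sigma}=H^i(\mathbb Z[1/\Sigma],T_d\otimes\Lambda)[1/2].$$
For a prime $q\notin S$ with $q\nmid d$, put $P_{q,d}=\det(\sigma_q-q\mid T_d\otimes\Lambda)$. Then $P_{q,d}(0)\ne0$. Write $\ell_{\mathfrak p}$ for length at a height one prime $\mathfrak p\ne(\pi)$ of $\Lambda$. We use three consequences of [Ka], all valid at the prime 2.

**(K1)** (Theorems 12.4 and 12.5(1).) The module $\mathbf H^2_{d,\Sigma}$ is torsion. The module $\mathbf H^1_d=\mathbf H^1_{d,\Sigma}$ is independent of $\Sigma$ and free of rank one over $\Lambda[1/2]$. It contains a class $z_d$ with the following property. For $\psi$ of finite order on $\Gamma$, the dual exponential of the specialization $z_d(\psi)$ is $L(f\otimes\chi_d\psi,k)$, without its Euler factor at 2, times a nonzero factor independent of $\psi$.

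**(K2)** (Theorem 12.5(3) and the localization sequence.) There is an $h\in\Lambda$ with $h(0)\ne0$, independent of $d$ and $\Sigma$, such that
$$\ell_{\mathfrak p}(\mathbf H^2_{d,\Sigma})\le\ell_{\mathfrak p}(\mathbf H^1_d/z_d)+\operatorname{ord}_{\mathfrak p}\Big(h\prod_{q\in\Sigma\setminus S,\ q\nmid d}P_{q,d}\Big).$$
Here $h$ accounts for the local Iwasawa $H^2$ at $S$, which does not depend on $d$.

**(K3)** After enlarging $S$, there is a nonzero $\mu\in\Lambda$ with the following property. Let $Q$ be a finite set of primes outside $S$, and put $\Sigma=S\cup Q$. Let $\Delta_Q$ be the Galois group of the compositum of the $\mathbb Q(\sqrt d)$, for $d\in\mathcal D_S$ supported on $Q$. There is a class
$$\mathbf z_Q\in H^1(\mathbb Z[1/\Sigma],T\otimes\Lambda[\Delta_Q])$$
whose specialization at $\chi_d$ is $\mu\prod_{q\in Q,\,q\nmid d}P_{q,d}\cdot z_d$, up to a unit of $\Lambda[1/2]$. At the trivial character it is exactly $\prod_{q\in Q}q^{-2}P_{q,1}\cdot\mathbf z_\emptyset$.

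To obtain (K3), take $T$ to be Kato's lattice and corestrict his integral classes (8.1.3) of conductors $2^n\prod_Q q$. Fix a modular symbol with nonzero component of the required sign (Theorem 13.6). Fix also his two auxiliary integers, and add their prime factors to $S$. The norm relations (Proposition 8.12) give the factors $P_{q,d}$. Comparing dual exponentials (Theorems 6.6 and 9.7) in the rank one module $\mathbf H^1_d$ identifies the specializations, as in §§13.9–13.10. The element $\mu$ consists of the two auxiliary factors and the Euler factors at the odd primes dividing $N$. It is independent of $d$ because $\chi_d$ is trivial at $S$. Enlarging $S$ is harmless, since it only shrinks $\mathcal D_S$.

### A substitute for parity

**Lemma 6.1.** *If $d\in\mathcal D_S$ and $\operatorname{loc}_2z_d(1)\ne0$, then $L(f\otimes\chi_d,k)\ne0$.*

*Proof.* Identify $V_d$ with $V$ locally at 2. The root numbers satisfy
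$$\epsilon(f\otimes\chi_d\psi)=\psi(d)^2\,\epsilon(f\otimes\psi).$$
By Rohrlich's theorem [Ka, Theorem 13.5], the ratio
$$u_\psi=\psi(d)^{-1}L(f\otimes\chi_d\psi,k)/L(f\otimes\psi,k)$$
is defined and nonzero for almost all $\psi$. The functional equation gives $u_\psi=u_{\psi^{-1}}$.

Put $z=z_1$. Let $z'$ be $z_d$ multiplied by the element of $\Gamma$ that specializes to $\psi(d)^{-1}$. Rescale $u_\psi$ by the constant factors in (K1). For almost all $\psi$, the class $z'(\psi)-u_\psi z(\psi)$ then lies in the Bloch–Kato subspace $H^1_f$ at 2. These subspaces for $\psi$ and $\psi^{-1}$ are orthogonal under the local Tate pairing.

Global reciprocity gives
$$\langle z(\psi),z(\psi^{-1})\rangle_2=\langle z'(\psi),z'(\psi^{-1})\rangle_2=0$$
for $\psi=1$ and for almost all other $\psi$, since the local cohomology away from 2 vanishes. Expanding the orthogonality relation, we obtain
$$\langle z(\psi),z'(\psi^{-1})\rangle_2+\langle z'(\psi),z(\psi^{-1})\rangle_2=0$$
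for infinitely many $\psi$. The left side is the specialization of an element of $\Lambda[1/2]$, so it also vanishes at $\psi=1$.

The pairing on $H^1(\mathbb Q_2,V)$ is symmetric. Hence $z'(1)$ is orthogonal to the isotropic vector $z(1)$. The latter has nonzero dual exponential, because $L(f,k)\ne0$. In a nondegenerate plane, $\operatorname{loc}_2z'(1)$ must then be a multiple of $\operatorname{loc}_2z(1)$. If that multiple is nonzero, (K1) gives $L(f\otimes\chi_d,k)\ne0$. ∎

### An element of the group ring

**Proposition 6.2.** *There are an integer $b\ge1$ and, for each $Q$, an element $u_Q\in\mathcal O[\Delta_Q]$ such that:*

*(i) $u_Q(1)\notin2^b\mathcal O$;*

*(ii) if $u_Q(\chi_d)\ne0$ and $\mathrm{Sha}^1(V_d)=0$, then $L(f\otimes\chi_d,k)\ne0$.*

*Proof.* Put $M=T\otimes\Lambda[\Delta_Q]$, and let $n$ be the number of odd primes in $\Sigma=S\cup Q$. By (2.1), the relations of $G_\Sigma$ are $c^2$ and the $n$ tame relations. Evaluating cocycles on $c$, $\gamma$ and the $\tau_p$ gives
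$$Z^1(G_\Sigma,M)=\ker\big(A:M^-\oplus M\oplus M^n\to M^n\big),$$
where $M^-=\ker(1+c)$ is free of rank one.

Let $D$ be the determinant of the block $A_1:M^n\to M^n$. Modulo $\pi$ and the augmentation ideal of $\Delta_Q$, the module $M$ has a filtration with two quotients $\mathbf k[[t]]$. On each quotient, $A_1$ is diagonal with entries $\sigma_p-1$. These entries are nonzero, because no odd prime splits completely in the cyclotomic $\mathbb Z_2$-extension. So $D$ is a unit of the local ring $\Lambda_{(\pi)}[\Delta_Q]$.

Project a cocycle representing $\mathbf z_Q$, and the coboundaries of a fixed basis of $T$, to the rank three module $M^-\oplus M$. Let $D_0$ be the resulting determinant, and put
$$U_Q=D_0/D\in\Lambda_{(\pi)}[\Delta_Q].$$

Specialize at $\chi_d$ and localize at $\mathfrak p\ne(\pi)$. The exact sequence
$$0\to Z^1\to M^-\oplus M\to\operatorname{coker}A_1\to\operatorname{coker}A\to0$$
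shows that $\operatorname{ord}_{\mathfrak p}U_Q(\chi_d)=\ell_{\mathfrak p}(\mathbf H^1_d/\mathbf z_Q(\chi_d))-\ell_{\mathfrak p}(\operatorname{coker}A)$.

After inverting 2 and reducing modulo any power of $\mathfrak p$, the complex $M\to M^-\oplus M^{n+1}\to M^n$ computes Galois cohomology in degrees 0 and 1. By Tate's formula it also has the correct Euler characteristic. Hence $\operatorname{coker}A$ and $\mathbf H^2_{d,\Sigma}$ have the same length at $\mathfrak p$, and
$$\operatorname{ord}_{\mathfrak p}U_Q(\chi_d)=\ell_{\mathfrak p}(\mathbf H^1_d/\mathbf z_Q(\chi_d))-\ell_{\mathfrak p}(\mathbf H^2_{d,\Sigma}).\tag{6.1}$$

By (K2) and (K3), every $hU_Q(\chi_d)$ lies in $\Lambda[1/2]$. Since $\Lambda[1/2]\cap\Lambda_{(\pi)}=\Lambda$, we conclude that $hU_Q\in\Lambda[\Delta_Q]$. Put $e=\operatorname{ord}_t\mu$, and let $u_Q$ be the coefficient of $t^e$ in $hU_Q$. At $\mathfrak p=(t)$, (6.1) reads
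$$\operatorname{ord}_tU_Q(\chi_d)=e+\ell_{(t)}(\mathbf H^1_d/z_d)-\ell_{(t)}(\mathbf H^2_{d,\Sigma}).\tag{6.2}$$

For $d=1$ both lengths vanish, by $L(f,k)\ne0$ and (K2). Thus $u_\emptyset(1)\ne0$. At the trivial character, the row of $A$ for $q\in Q$ is $(\sigma_q-q)x(\tau_q)$. Passing from $\emptyset$ to $Q$ therefore multiplies $D$ by $\prod_QP_{q,1}$. By (K3), it multiplies $D_0$ by $\prod_Q q^{-2}P_{q,1}$. So $u_Q(1)$ has the same valuation as $u_\emptyset(1)$, which proves (i).

Suppose $\mathrm{Sha}^1(V_d)=0$. Poitou–Tate duality gives $H^2(\mathbb Z[1/\Sigma],V_d)=0$, so the last length in (6.2) is zero. If also $u_Q(\chi_d)\ne0$, then (6.2) shows that $z_d\notin t\mathbf H_d^1$. Hence $z_d(1)\ne0$. Localization at 2 is injective because $\mathrm{Sha}^1(V_d)=0$, so Lemma 6.1 gives (ii). ∎

### Counting

Choose characters $\chi^{(1)},\dots,\chi^{(b)}$ of $\Delta_Q$ independently and uniformly. The sum of $u_Q$ over their $2^b$ subproducts lies in $2^b\mathcal O$, as one checks on each group element. By (i), $u_Q$ is nonzero at some nonempty subproduct. Each nonempty subproduct is uniformly distributed. So $u_Q$ is nonzero on a proportion at least $2^{-b}$ of the characters.

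Let $\mathcal K$ be the set of $d\in\mathcal D_S$ for which $L(f\otimes\chi_d,k)\ne0$ or $\mathrm{Sha}^1(V_d)\ne0$. Form a random set $Q$ by including each prime $p\le X$ outside $S$ independently with probability $2/(p+1)$. Let $d$ be the product of a uniformly random subset of $Q$.

Given $Q$, we have $d\in\mathcal D_S$ with probability at least $2^{-|S|}$, and in that case $\chi_d$ is a uniform character of $\Delta_Q$. By (ii),
$$\Pr(d\in\mathcal K)\ge2^{-|S|-b}.$$

On the other hand, each prime divides $d$ independently with probability $1/(p+1)$. So each value of $d$ has probability $\ll1/(d\log X)$, and the mean of $\log d$ is $O(\log X)$. By Markov's inequality there is a constant $C$ such that
$$\sum_{d\le X^C,\ d\in\mathcal K}\frac1d\gg\log X .$$
By Theorem 3, the $d$ with $\mathrm{Sha}^1(V_d)\ne0$ contribute $o(\log X)$. This proves Theorem 2. ∎

## 7. Proof of Theorem 1

Let $r=2k+1\ge5$. Put $e=24$ if $3\nmid r$, and $e=8$ otherwise. By Yang [Y, Theorems 1 and 2], $\eta(e\tau)^r$ lies in a Hecke-stable space of cusp forms of weight $r/2$, supported on exponents prime to $e$. As a Hecke module, this space is a quadratic twist of a space of newforms of weight $2k$ and level 6 or 2.

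Hence some polynomial in the operators $T(p^2)$, $p\nmid e$, sends $\eta(e\tau)^r$ to a nonzero eigenform $g=\sum b(n)x^n$, where $x=\exp(2\pi i\tau)$. Its Shimura lift is a quadratic twist of a newform of level 6 or 2. Such a newform has no CM and is not supercuspidal at 2. By [OT, Theorem 1.1], it satisfies the hypothesis on $\lambda$ in Theorem 2.

The Hecke relations give a squarefree $n_0$ with $b(n_0)\ne0$. Let $S$ consist of $\infty$ and the primes dividing $6n_0$. Waldspurger's theorem [W, Théorème 1 and Corollaire 2] gives a quadratic twist $f$ of the Shimura lift such that $L(f,k)\ne0$ and, for $d\in\mathcal D_S$,
$$b(n_0d)\ne0\iff L(f\otimes\chi_d,k)\ne0 .$$
By Theorem 2, these $d$ have positive lower logarithmic density.

For squarefree $n$, the coefficient $b(n)$ is a linear combination of the coefficients of $x^{nj^2}$ in $\eta(e\tau)^r$, with $j$ bounded in terms of the Hecke polynomial. So each such $d$ gives an integer $n$ with
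$$a_r(n)\ne0,\qquad en+er/24=n_0dj^2,\qquad j=O_r(1).$$
Distinct $d$ give distinct $n$, and $n\ll_r d$. This proves the lower bound in Theorem 1. A set of density zero has logarithmic density zero, so $\eta^r$ is not lacunary. The results of Euler, Jacobi and Serre give the rest of the classification. ∎
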